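\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The optimal Cordes condition for kinetic equations]{The Optimal Cordes Condition for Kinetic Equations with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

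\begin{abstract}
Strong solvability is studied for the Kolmogorov equation $\partial_tu+v\cdot\nabla_xu-a\Delta_vu=f$ with a merely measurable coefficient $\lambda\le a(t,x,v)\le\Lambda$. In every dimension, maximal $L^2$ regularity holds for all such $a$ if and only if $\Lambda/\lambda<(7+3\sqrt5)/2$. At and above this ratio, there is a coefficient for which maximal $L^p$ regularity fails for every $p\in(1,\infty)$. We also find the threshold for fractional diffusions and for Cordes classes of matrices, and prove uniqueness in law for the associated processes below it.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the kinetic equation
\begin{equation}\label{eq}
Yu+a(t,x,v)Lu=f\quad\mbox{in }Q_T:=(0,T)\times\R^n\times\R^n,\qquad u|_{t=0}=0,
\end{equation}
where $n\ge1$, $\sigma\in(0,2]$ and
\[
Y:=\partial_t+v\cdot\nabla_x,\qquad L:=(-\Delta_v)^{\sigma/2}.
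\]
The case $\sigma=2$ is Kolmogorov's equation. The coefficient is only assumed to be measurable, with $0<\lambda\le a\le\Lambda$.

Our aim is to decide when \eqref{eq} has an $L^p$ theory, in the sense that each $f\in L^p$ gives a unique solution with $u,Yu,Lu\in L^p$. The answer depends on the number
\begin{equation}\label{R}
R_\sigma:=\left(\frac{1+\sigma+\sqrt{1+2\sigma}}{\sigma}\right)^2,\qquad R_2=\frac{7+3\sqrt5}{2}=6.854\ldots
\end{equation}
If $\Lambda/\lambda<R_\sigma$, the $L^p$ theory holds for every $a$ when $p$ is equal or close to $2$. If $\Lambda/\lambda\ge R_\sigma$, there is an $a$ for which it fails for all $p\in(1,\infty)$ at once (Corollary~\ref{main}). We also treat matrix coefficients and fully nonlinear equations. As an application, uniqueness in law holds for
\begin{equation}\label{sde}
dX_t=V_t\,dt,\qquad dV_t=b(t,X_t,V_t)\,d\beta_t
\end{equation}
from every initial distribution. Here $\beta$ is a Brownian motion in $\R^n$ and $b$ is any positive Borel function with $\sup b/\inf b<(3+\sqrt5)/2$.

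For elliptic and parabolic equations, the $L^2$ theory with measurable coefficients goes back to Cordes and Talenti, and its extension to $p$ near $2$ to Campanato; see \cite{MPS}. It rests on exact integral identities. The parabolic one says that $\partial_tu$ and $\Delta u$ are orthogonal in $L^2$ for compactly supported $u$. As a result, $\partial_tu-a\Delta u=f$ is solvable in $W^{1,2}_2$ for \emph{every} ratio $\Lambda/\lambda$. Related estimates give uniqueness in law for one-dimensional diffusions with measurable coefficients \cite[Section 7.3]{SV}. Counterexamples for $p$ away from $2$ were found by Krylov \cite{Kry}.

For kinetic equations with constant coefficients, $L^2$ and $L^p$ estimates were proved in \cite{Bou,BCLP} when $\sigma=2$ and in \cite{Ale,CZ} when $\sigma<2$. Bramanti--Cerutti--Manfredini \cite{BCM} treated VMO coefficients, and Niebel--Zacher \cite{NZ} uniformly continuous ones. Dong--Yastrzhembskiy \cite{DY} allowed coefficients which are measurable in $t$ and have small mean oscillation in $(x,v)$. Uniqueness in law was obtained for continuous coefficients in \cite{Pri,Men}; see \cite{Zha} for a generalized martingale problem with coefficients independent of $v$. For measurable coefficients, Abedin--Tralli \cite{AT} proved a Harnack inequality under a Cordes--Landis condition. Recently the Aleksandrov and Krylov--Safonov estimates were established for all ellipticity ratios \cite{LMMNSZ,HZ}. These results give no $L^2$ bound for second derivatives.

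This leaves the question whether the parabolic $L^2$ theory survives the addition of the transport term. A perturbation of the constant coefficient estimates covers ratios close enough to $1$. To our knowledge it was not known, even for $n=1$, whether any restriction is necessary. The difficulty is that $Yu$ and $Lu$ are no longer orthogonal. We compute the smallest angle between them:
\begin{equation}\label{angle}
\left|\int Yu\,Lu\right|\le\frac{\sigma}{1+\sigma}\|Yu\|_2\|Lu\|_2\qquad\mbox{for }u\in C_c^\infty(\R^{1+2n}).
\end{equation}
This gives solvability below $R_\sigma$. We then show that this angle is the true obstruction, by superposing waves which almost saturate \eqref{angle} at infinitely many scales.

Section \ref{S2} fixes notation and collects the results that we quote. The $L^2$ estimates are proved in Section \ref{S3}, and uniqueness in law in Section \ref{S4}. Section \ref{S5} contains the examples which show that the threshold is optimal. An estimate for localized waves is proved in the Appendix.

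\section{Preliminaries}\label{S2}

We write $z=(t,x,v)$ and $\langle v\rangle:=(1+|v|^2)^{1/2}$. The space $\Sym$ of real symmetric matrices carries the norm $|M|^2=\Tr(M^2)$. We set $r^\pm:=\max\{\pm r,0\}$ and
\[
c_\sigma:=\frac{\sigma}{1+\sigma},\qquad\rho_\sigma:=\sqrt{1-c_\sigma^2}=\frac{\sqrt{1+2\sigma}}{1+\sigma},\qquad\mbox{so that}\quad R_\sigma=\frac{1+\rho_\sigma}{1-\rho_\sigma}.
\]

For $\sigma=2$ put $\cH u:=D_v^2u$. For $\sigma<2$, suppressing $t$ and $x$, put
\begin{align*}
D^\sigma u(v)&:=\frac{C_{n,\sigma}}{2}\int_{\R^n}\big(u(v+y)+u(v-y)-2u(v)\big)\frac{y\otimes y}{|y|^{n+2+\sigma}}\,dy,\\
\cH u&:=\frac1\sigma\big\{(n+\sigma)D^\sigma u-\Tr(D^\sigma u)Id\big\},
\end{align*}
where $C_{n,\sigma}$ is chosen so that $\Tr D^\sigma=-L$. Polar coordinates and the identity $\int_{|y|=1}|y_1|^{\sigma+2}=\frac{1+\sigma}{n+\sigma}\int_{|y|=1}|y_1|^\sigma$ give
\begin{equation}\label{symbol}
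\cH e^{i\eta\cdot v}=-|\eta|^{\sigma-2}(\eta\otimes\eta)\,e^{i\eta\cdot v}.
\end{equation}
In other words, $\cH u$ is the velocity Hessian of the Riesz potential $(-\Delta_v)^{\sigma/2-1}u$. The operator with kernel $y^TAy/|y|^{n+2+\sigma}$ then takes the second order form
\begin{equation}\label{As}
\Tr(AD^\sigma u)=\Tr(A_\sigma\cH u),\qquad A_\sigma:=\frac{\sigma A+\Tr(A)Id}{n+\sigma}.
\end{equation}
This reduction is due to Guillen--Schwab \cite[Lemma 5.1]{GS}, and we use it in the form given by Kitano \cite{Kit}. It allows us to treat local and nonlocal equations together.

\begin{dfn}
For $\theta\in[0,1]$ and $\rho\in[0,1)$, we set $|M|_\theta^2:=(1-\theta)(\Tr M)^2+\theta|M|^2$ and define the Cordes class
\[
\cC_{\theta,\rho}:=\{B\in\Sym:\ |\Tr(BM)-\Tr M|\le\rho|M|_\theta\ \mbox{ for all }M\in\Sym\}.
\]
\end{dfn}

This set is compact and convex, and its elements satisfy $(1-\rho)Id\le B\le(1+\rho)Id$. The two extreme cases are
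\[
\cC_{0,\rho}=\{a\,Id:|a-1|\le\rho\},\qquad\cC_{1,\rho}=\{B:|B-Id|\le\rho\}.
\]

Let $u^\sharp(t,x,v):=u(t,x+tv,v)$, so that $(Yu)^\sharp=\partial_tu^\sharp$. For $1<p<\infty$, we denote by $S^p$ the Banach space of all $u\in L^p(Q_T)$ such that
\[
\cD u:=(Yu,\cH u)\in L^p(Q_T;\R\times\Sym)
\]
in the sense of distributions. Then $u^\sharp\in W^{1,p}(0,T;L^p(\R^{2n}))$, so $u(t)$ is defined for each $t\in[0,T]$. We put $S^p_0:=\{u\in S^p:u(0)=0\}$.

If $u\in S^2$ and $U(t,\xi,\eta)$ is the Fourier transform of $u^\sharp$ in $(x,v)$, then
\begin{equation}\label{fourier}
(Yu)^\sharp\ \mbox{ and }\ (Lu)^\sharp\quad\mbox{have the transforms}\quad\partial_tU\ \mbox{ and }\ |\eta-t\xi|^\sigma U.
\end{equation}
Moreover, \eqref{symbol} and Plancherel's theorem give $\Tr\cH u=-Lu$ and
\begin{equation}\label{MT}
\big\||\cH u|_\theta\big\|_2=\|\cH u\|_2=\|Lu\|_2.
\end{equation}

We quote two theorems. The first is needed only for the case $p\neq2$ of Theorem~\ref{thm3}. Note that $\|\cH u\|_p$ and $\|Lu\|_p$ are comparable, since the Riesz transforms are bounded.

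\begin{thm}[\cite{BCLP,CZ,NZ}]\label{Lp}
For $1<p<\infty$, the operator $Y+L:S^p_0\to L^p(Q_T)$ is an isomorphism. Its inverse is given by Duhamel's formula, so the inverses for different $p$ are consistent.
\end{thm}

The second is the kinetic Krylov--Safonov estimate. It is needed only for singular initial distributions in Section \ref{S4}.

\begin{thm}[\cite{HZ}; see also \cite{LMMNSZ}]\label{KS}
Let $\mathcal O\subset\R^{1+2n}$ be open and $K\subset\mathcal O$ be compact. There are $\alpha,C>0$, depending only on $n,\lambda,\Lambda,K,\mathcal O$, with the following property. If $B$ is smooth, $\lambda Id\le B\le\Lambda Id$, and $u$ is a bounded smooth solution of $Yu=\Tr(BD_v^2u)$ in $\mathcal O$, then $\|u\|_{C^\alpha(K)}\le C\|u\|_{L^\infty(\mathcal O)}$.
\end{thm}

Finally, we introduce the waves used in Section \ref{S5}. They are versions of the sheared plane waves of Kelvin and Orr. Let $W\in C_c^\infty((-\ell,\ell))$ be real and $\e\in(0,1)$. Let $s=s_\e(t)\in[-\ell,\ell)$ be congruent to $t/\e^\sigma$ modulo $2\ell$, and set
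\begin{equation}\label{wave}
\begin{gathered}
\varphi_\e:=\frac{x_1}{\e^{1+\sigma}}-\frac{sv_1}{\e},\qquad\Phi_\e:=\e^\sigma W(s)\cos\varphi_\e,\qquad Z_\e:=\zeta(s)\cos\varphi_\e,\\
\zeta(s):=\big(W'(s),\,-|s|^\sigma W(s)\,e_1\otimes e_1\big)\in\R\times\Sym.
\end{gathered}
\end{equation}
The function $\Phi_\e$ is smooth, because it vanishes near the jumps of $s_\e$.

\begin{prop}\label{waves}
\begin{enumerate}
\item[(i)] For each $\chi\in C_c^\infty(\R^{1+2n})$ there is $C$, independent of $\e$, such that
\[
|\cD(\chi\Phi_\e)-\chi Z_\e|\le C\e^{\sigma/2}\langle v\rangle^{-n-\sigma}.
\]
\item[(ii)] Let $q$ be a quadratic form on $\R\times\Sym$. As $\e\to0$, we have
\[
Z_\e\rightharpoonup0\quad\mbox{and}\quad q(Z_\e)\rightharpoonup\frac1{4\ell}\int_{-\ell}^{\ell}q(\zeta(s))\,ds\qquad\mbox{weakly-$*$ in }L^\infty(\R^{1+2n}).
\]
\end{enumerate}
\end{prop}

\noindent The proof is in the Appendix.

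\section{$L^2$ estimates}\label{S3}

The goal of this section is the following solvability theorem.

\begin{thm}\label{thm3}
Let $\theta\in[0,1]$ and $0\le\rho<\rho_\sigma$. Let $F(z,M)$ be measurable in $z$, with $F(z,0)=0$ and
\begin{equation}\label{cordes}
|F(z,M)-F(z,N)-\Tr(M-N)|\le\rho|M-N|_\theta\qquad\mbox{for }M,N\in\Sym.
\end{equation}
Then for every $f\in L^2(Q_T)$ there is a unique $u\in S_0^2$ with $Yu-F(z,\cH u)=f$, and
\begin{equation}\label{est}
\max\{\|Yu\|_2,\|\cH u\|_2\}\le\frac{\|f\|_2}{\rho_\sigma-\rho}.
\end{equation}
Moreover, there is $\delta=\delta(n,\sigma,\rho,T)>0$ such that for $|p-2|<\delta$ the equation is uniquely solvable in $S^p_0$ for each $f\in L^p(Q_T)$, with $\|\cD u\|_p\le C\|f\|_p$.
\end{thm}

\begin{rem}
Condition \eqref{cordes} holds for $F(z,M)=\Tr(B(z)M)$ if $B$ is measurable with values in $\cC_{\theta,\rho}$. It is preserved by countable infima and suprema, so Bellman and Isaacs equations are included.
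\end{rem}

\begin{rem}
If $\sigma\le7/8$, the theorem applies to $\Tr(A(z)D^\sigma u)$ for \emph{every} measurable $A\ge0$ with $\Tr A=n$. Indeed, \eqref{As} gives $|A_\sigma-Id|\le\sigma\sqrt{n^2-n}/(n+\sigma)<\sigma$, and $\sigma<\rho_\sigma$ in this range.
\end{rem}

In view of \eqref{fourier}, the main point is an inequality on the real line.

\begin{lem}\label{line}
Let $\kappa\ge0$ and $w(s):=(s^2+\kappa^2)^{\sigma/2}$. If $U\in H^1(\R)$ is real and $wU\in L^2(\R)$, then
\begin{equation}\label{oneD}
\left|\int_\R wUU'\,ds\right|\le c_\sigma\|U'\|_2\|wU\|_2.
\end{equation}
For $\kappa=0$, equality holds for some $U\neq0$ with $\int wUU'<0$.
\end{lem}

\begin{rem}
For $\sigma=2$, this amounts to the known fact that the least $\mu>0$ for which $-U''+s^4U=\mu sU$ has a nontrivial decaying solution is $\mu=3$; see \cite{BW}. The proof below covers all $\sigma\in(0,2]$ and $\kappa\geq0$.
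\end{rem}

\begin{proof}
By truncation and mollification, it suffices to prove \eqref{oneD} for $U\in C_c^\infty(\R)$. Write $w_0(s):=|s|^\sigma$.

Suppose first that $\kappa=0$. Let $E$ and $O$ be the even and odd parts of $U$. Since $O(0)=0$, integration by parts gives
\begin{gather*}
\int_0^\infty\Big(O'-\frac Os\Big)^2ds=\int_0^\infty (O')^2ds,\\
\int_\R w_0UU'\,ds=2\int_0^\infty s^\sigma(EO)'\,ds=-2\sigma\int_0^\infty s^{\sigma-1}EO\,ds.
\end{gather*}
Expanding the squares and using these relations, we obtain
\begin{multline}\label{sos}
2\int_0^\infty\Big\{(E'+s^\sigma O)^2+\Big(O'-\frac Os+s^\sigma E\Big)^2\Big\}ds\\
=\|U'\|_2^2+\|w_0U\|_2^2+\frac2{c_\sigma}\int_\R w_0UU'\,ds.
\end{multline}
Hence the right-hand side is nonnegative. Applying this to $U(\pm rs)$ with $r>0$, we find
\[
\frac{2}{c_\sigma}\left|\int_\R w_0UU'\,ds\right|\le r^{1+\sigma}\|U'\|_2^2+r^{-1-\sigma}\|w_0U\|_2^2,
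\]
and \eqref{oneD} follows by minimizing in $r$.

Next let $\kappa>0$. We use a polarization. For $s\ge0$, put
\[
V(s):=\max\{|U(s)|,|U(-s)|\},\qquad V(-s):=\min\{|U(s)|,|U(-s)|\}.
\]
Then $V$ is Lipschitz with compact support, $\|V'\|_2=\|U'\|_2$, and $\|w_0V\|_2=\|w_0U\|_2\le\|wU\|_2$. Since $\sigma\le2$, we have $0\le w'\le w_0'$ on $(0,\infty)$. Therefore
\begin{align*}
\left|\int_\R wUU'\,ds\right|&=\frac12\left|\int_0^\infty w'(s)\big(U(s)^2-U(-s)^2\big)ds\right|\\
&\le\frac12\int_0^\infty w_0'(s)\big(V(s)^2-V(-s)^2\big)ds=-\int_\R w_0VV'\,ds,
\end{align*}
and the case $\kappa=0$ applied to $V$ proves \eqref{oneD}.

To find an extremal, let $\nu:=\frac{2+\sigma}{2+2\sigma}$ and $\tau:=\frac{s^{1+\sigma}}{1+\sigma}$. For $s>0$ define
\[
E:=\tau^\nu K_\nu(\tau),\qquad O:=\tau^\nu K_{1-\nu}(\tau)=\tau^{1/(1+\sigma)}\cdot\tau^{1-\nu}K_{1-\nu}(\tau),
\]
where $K_\nu$ is the modified Bessel function of the second kind. The formula $\frac{d}{d\tau}(\tau^\mu K_\mu)=-\tau^\mu K_{1-\mu}$, with $\mu=\nu$ and $\mu=1-\nu$, shows that
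\[
E'=-s^\sigma O,\qquad O'=O/s-s^\sigma E.
\]
The functions $E$ and $O/s$ have finite limits at $0$ and decay exponentially. Extend $E$ evenly and $O$ oddly, and let $U:=E+O$. The computation of \eqref{sos} is valid for this $U$, and the left-hand side vanishes. Thus $-\int w_0UU'\ge c_\sigma\|U'\|_2\|w_0U\|_2$, as required.
\end{proof}

For $\xi\ne0$, the function $t\mapsto|\eta-t\xi|^\sigma$ is a positive multiple of a translate of a weight $w$ from Lemma \ref{line}. So \eqref{oneD} holds for it as well. By \eqref{fourier} and the Cauchy--Schwarz inequality, this proves \eqref{angle}. It also gives the next estimate.

\begin{lem}\label{const}
For each $g\in L^2(Q_T)$ there is a unique $u=:Gg\in S_0^2$ with $Yu+Lu=g$, and
\[
\max\{\|Yu\|_2,\|Lu\|_2\}\le\rho_\sigma^{-1}\|g\|_2.
\]
\end{lem}

\begin{proof}
Extend $g$ by zero to $t\in\R$, and let $h$ be the Fourier transform of $g^\sharp$. Fix $(\xi,\eta)$ with $\xi\neq0$ and $h(\cdot,\xi,\eta)\in L^2(\R)$, and put $w(t):=|\eta-t\xi|^\sigma$. By \eqref{fourier}, the problem becomes $U'+wU=h$, $U(0)=0$. Its only solution is
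\[
U(t)=\int_{0}^t\exp\Big(-\int_r^tw\Big)h(r)\,dr.
\]
It vanishes for $t\le0$ and decays exponentially as $t\to\infty$, so $U\in H^1(\R)$ and $wU\in L^2(\R)$. Applying \eqref{oneD} to the real and imaginary parts, we get
\[
\|h\|_2^2\ge\|U'\|_2^2-2c_\sigma\|U'\|_2\|wU\|_2+\|wU\|_2^2\ge(1-c_\sigma^2)\max\{\|U'\|_2^2,\|wU\|_2^2\}.
\]
Also $\|U\|_{L^2(0,T)}\le T\|U'\|_2$. Integration in $(\xi,\eta)$ finishes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm3}.}
We use the classical fixed point argument of Cordes theory \cite{MPS}. A function $u=Gg$ solves the equation if and only if
\[
g=F(z,\cH Gg)-\Tr(\cH Gg)+f.
\]
By \eqref{cordes}, \eqref{MT} and Lemma \ref{const}, the right-hand side is a contraction of $g\in L^2(Q_T)$ with constant $\rho/\rho_\sigma$. Its fixed point satisfies $\|g\|_2\le(1-\rho/\rho_\sigma)^{-1}\|f\|_2$, which gives \eqref{est}.

Let $N_p$ be the $L^p$ norm of the linear map $g\mapsto(\sqrt{1-\theta}\,\Tr\cH Gg,\sqrt\theta\,\cH Gg)$. It is finite by Theorem \ref{Lp}, and $N_2\le\rho_\sigma^{-1}$. By the Riesz--Thorin theorem, $\rho N_p<1$ for $p$ near $2$, and the same contraction argument applies in $L^p$. \qed

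\section{Uniqueness in law}\label{S4}

Let $B:[0,\infty)\times\R^{2n}\to\cC_{\theta,\rho}$ be Borel. We say that the law of a c\`adl\`ag process $\Xi_t=(X_t,V_t)$ solves the martingale problem for $B$ if
\[
\phi(t,\Xi_t)-\int_0^t\big(Y\phi+\Tr(B\cH\phi)\big)(r,\Xi_r)\,dr
\]
is a martingale for every $\phi\in C_c^\infty(\R^{1+2n})$. For $\sigma=2$, this corresponds to $dX=V\,dt$, $dV=\sqrt{2B}\,d\beta$. For $\sigma<2$, the case of interest is $B=A_\sigma$ with $A\ge0$, where $V$ jumps with intensity $C_{n,\sigma}\,y^TAy\,|y|^{-n-2-\sigma}$.

\begin{thm}\label{thm4}
Assume $\rho<\rho_\sigma$. For each absolutely continuous initial distribution, the martingale problem for $B$ has at most one solution. If $\sigma=2$, this holds for every initial distribution.
\end{thm}

\begin{rem}
The statement about \eqref{sde} is the case $\theta=0$, after a rescaling of $t$ and $x$, because $\sqrt{R_2}=(3+\sqrt5)/2$. For the existence of solutions when $\sigma=2$, see \cite{HZ}. We do not claim that $\rho_\sigma$ is optimal for uniqueness in law.
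\end{rem}

The map $(t,x,v)\mapsto(T-t,-x,v)$ turns $Y$ into $-Y$ and preserves $\cH$. Hence, for $g\in L^2(Q_T)$, Theorem \ref{thm3} gives a unique $u_B\in S^2$ with
\[
Yu_B+\Tr(B\cH u_B)=-g,\qquad u_B(T)=0,
\]
and
\begin{equation}\label{back}
\|\cH u_B\|_2\le\frac{\|g\|_2}{\rho_\sigma-\rho},\qquad\|u_B(0)\|_2\le\sqrt T\,\|Yu_B\|_2\le\frac{\sqrt T\,\|g\|_2}{\rho_\sigma-\rho}.
\end{equation}
The difference $u_{B'}-u_B$ solves the same problem with coefficient $B'$ and with $g$ replaced by $\Tr((B'-B)\cH u_B)$. So, for coefficients with values in $\cC_{\theta,\rho}$,
\begin{equation}\label{stab}
B_j\to B\ \mbox{ locally in measure}\quad\Longrightarrow\quad u_{B_j}(0)\to u_B(0)\ \mbox{ in }L^2(\R^{2n}).
\end{equation}

The following duality formula is the key step. Its proof uses Krylov's device of averaging the coefficient against the solution; see also \cite{Fig,LMMNSZ}.

\begin{lem}\label{dual}
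Let $m_t$ be the law of $\Xi_t$ under a solution of the martingale problem, and let $g\in C_c^\infty(Q_T)$. If $m_0$ has a density in $L^2(\R^{2n})$, then
\begin{equation}\label{rep}
\int_0^T\!\!\int g\,dm_t\,dt=\int u_B(0)\,dm_0.
\end{equation}
If $\sigma=2$, then $u_B(0)$ has a bounded continuous representative, and \eqref{rep} holds for every $m_0$.
\end{lem}

\begin{proof}
Taking expectations, we have for $\phi\in C_c^\infty([0,T)\times\R^{2n})$
\begin{equation}\label{FP}
\int_0^T\!\!\int\big(Y\phi+\Tr(B\cH\phi)\big)dm_t\,dt=-\int\phi(0)\,dm_0.
\end{equation}
Let $k_\e$ be the centered Gaussian density on $\R^{2n}$ with covariance $\e^2Id$. For a family of measures $\mu_t$, put
\[
\mu^\e(t,x,v):=\int k_\e\big(x-x'-t(v-v'),\,v-v'\big)\,d\mu_t(x',v').
\]
The maps $(t,x,v)\mapsto(t,x+x_0+tv_0,v+v_0)$ commute with $Y$ and $\cH$. We compose $\phi$ with them in \eqref{FP} and integrate against $k_\e(x_0,v_0)$. This yields
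\begin{equation}\label{FPe}
\int_{Q_T}\Big(m^\e\,Y\phi+\Tr\big((Bm)^\e\cH\phi\big)\Big)dz=-\int\phi(0)\,(k_\e*m_0)\,dx\,dv.
\end{equation}

The functions $m^\e$, $(Bm)^\e$ and $k_\e*m_0$ are bounded and integrable. Hence \eqref{FPe} extends by density to all $\phi\in S^2$ with $\phi(T)=0$. To check the density, first truncate the Fourier transform of $\phi^\sharp$. By \eqref{fourier}, the truncations converge in $S^2$. They lie in the subspace of $H^1(0,T;H^2(\R^{2n}))$ of functions vanishing at $T$. There $C_c^\infty([0,T)\times\R^{2n})$ is dense, and the norm of $\phi^\sharp$ controls the $S^2$ norm of $\phi$.

Now define
\[
B^\e:=\frac{(Bm)^\e+B}{m^\e+1},\qquad\mbox{so that}\quad(Bm)^\e=m^\e B^\e+(B^\e-B).
\]
By convexity, $B^\e$ has values in $\cC_{\theta,\rho}$. We claim that $B^\e-B\to0$ in $L^2(Q_T)$. Fix $t$, and split $m_t=\mu+\nu$ into its absolutely continuous and singular parts. Then
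\[
|B^\e-B|\le|(B\mu)^\e-B\mu^\e|+C\min\{\nu^\e,1\}.
\]
The first term tends to $0$ in $L^1(\R^{2n})$. So does the second, because $\nu^\e\to0$ a.e.\ and the family $\nu^\e$ is tight. These $L^1$ norms are bounded uniformly in $t$ and $\e$, and $B^\e-B$ is bounded. The claim follows by dominated convergence.

Choose $\phi=u_{B^\e}$ in \eqref{FPe}. By the claim and \eqref{back},
\begin{equation}\label{lim}
\int_0^T\!\!\int g\,dm_t\,dt=\lim_{\e\to0}\int_{Q_T}g\,m^\e\,dz=\lim_{\e\to0}\int u_{B^\e}(0)\,(k_\e*m_0)\,dx\,dv.
\end{equation}
If $m_0$ has an $L^2$ density, then \eqref{stab} gives \eqref{rep}.

Let $\sigma=2$. We show that, for fixed $g$, the functions $u_{B}(0)$ are uniformly bounded and locally equicontinuous as $B$ ranges over all Borel maps into $\cC_{\theta,\rho}$. By \eqref{stab} and mollification, we may assume that $B$ is defined on $\R^{1+2n}$ and is smooth with bounded derivatives. Solve the backward problem on $(-1,T)$, with $g$ extended by zero. The solution $u_B$ is smooth by H\"ormander's theorem. The stochastic equation now has Lipschitz coefficients, so it can be started at any time $t$ with any probability density $m\in L^2$. The case of \eqref{rep} already proved gives $|\int u_B(t)m|\le T\|g\|_\infty$, and hence $|u_B|\le T\|g\|_\infty$. Since $g=0$ near $t=0$, Theorem \ref{KS} with time reversed gives the equicontinuity.

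Together with \eqref{stab}, this shows that $u_{B^\e}(0)\to u_B(0)$ boundedly and locally uniformly. Since $k_\e*m_0\to m_0$ weakly, \eqref{rep} follows from \eqref{lim}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm4}.}
We follow the conditioning argument of \cite[Section 6.2]{SV}. Let $P^1$ and $P^2$ be solutions with the same initial density $m_0$. Conditioning on the events $\{j\le m_0(\Xi_0)<j+1\}$, we may assume that $m_0$ is bounded. By \eqref{rep}, the laws of $\Xi_t$ agree for a.e.\ $t$, and so for all $t$ by right continuity. By \eqref{rep} and \eqref{back}, they have $L^2$ densities for $t$ in a set $\mathcal T$ of full measure.

Suppose that the laws of $(\Xi_{t_1},\dots,\Xi_{t_k})$ agree for some $t_1<\dots<t_k$ in $\mathcal T$. Let $\Theta\ge0$ be a bounded Borel function of these variables with mean $1$. Under $\Theta P^1$ and $\Theta P^2$, the process solves the martingale problem after time $t_k$, starting from the same $L^2$ density. By Lemma \ref{dual}, its laws at any time $t_{k+1}>t_k$ agree. Thus, by induction, all finite-dimensional distributions with times in $\mathcal T$ agree. As $\mathcal T$ is dense, $P^1=P^2$.

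If $\sigma=2$, no density is needed in Lemma \ref{dual}, and the same induction works for every initial distribution with $\mathcal T=[0,\infty)$. \qed

\section{Examples}\label{S5}

We now show that the bound $\rho<\rho_\sigma$ in Theorem \ref{thm3} is optimal for each $n$, $\sigma$ and $\theta$, and that changing the exponent $p$ does not help.

\begin{thm}\label{thm5}
Let $\theta\in[0,1]$.
\begin{enumerate}
\item[(i)] If $\rho_\sigma<\rho<1$, there are a measurable $B:Q_T\to\cC_{\theta,\rho}$ and a function $u\neq0$, belonging to $S^p_0$ for all $1<p\le2$, such that $Yu=\Tr(B\cH u)$ a.e.
\item[(ii)] If $\rho_\sigma\le\rho<1$, there is a measurable $B:Q_T\to\cC_{\theta,\rho}$ such that
\[
\inf_{u\in S_0^p\setminus\{0\}}\frac{\|Yu-\Tr(B\cH u)\|_p+\|u\|_p}{\|\cD u\|_p}=0\qquad\mbox{for every }1<p<\infty.
\]
\end{enumerate}
\end{thm}

\begin{coro}\label{main}
Let $n\ge1$, $\sigma\in(0,2]$ and $0<\lambda\le\Lambda$. The following are equivalent.
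\begin{enumerate}
\item[(a)] $\Lambda/\lambda<R_\sigma$.
\item[(b)] For every measurable $a:Q_T\to[\lambda,\Lambda]$, the map $Y+aL:S_0^2\to L^2(Q_T)$ is bijective.
\item[(c)] For every such $a$, there is $p\in(1,\infty)$ for which $Y+aL:S_0^p\to L^p(Q_T)$ is bijective.
\end{enumerate}
\end{coro}

\begin{proof}
Rescaling $t$ and $x$ by the same factor, we may assume $\lambda=1-\rho$ and $\Lambda=1+\rho$. Then (a) means $\rho<\rho_\sigma$. Take $\theta=0$. Theorem \ref{thm3} shows that (a) implies (b), and (b) clearly implies (c). If (a) fails, then so does (c), by Theorem \ref{thm5}(ii) and the open mapping theorem.
\end{proof}

\begin{rem}
It follows that the constant $\rho_\sigma^{-1}$ in the bound for $\|Lu\|_2$ in Lemma \ref{const} is the best possible. For Kolmogorov's operator it equals $3/\sqrt5$. For matrix coefficients with $n\ge2$, optimality refers to the radius of the classes $\cC_{\theta,\rho}$. We do not determine the optimal ratio for the full class $\lambda Id\le B\le\Lambda Id$.
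\end{rem}

The construction is a convex integration, with an iteration modeled on that of De Lellis--Sz\'ekelyhidi \cite{DS}. See \cite{AFS} for convex integration in the $L^p$ theory of elliptic equations, and \cite{GMS} for the use of nested oscillations to bound multipliers from below.

Fix any $\rho>\rho_\sigma$. For $P=(r,M)\in\R\times\Sym$, put
\[
q(P):=\rho^2|M|_\theta^2-(r-\Tr M)^2,\qquad e_\rho(P):=\big(|r-\Tr M|-\rho|M|_\theta\big)^+,
\]
and let $d_\pm(P):=\dist(P,\{\pm q\ge0\})$. The function $e_\rho$ is Lipschitz and vanishes exactly on $\{q\ge0\}$. Also, $d_\pm(P)\le|P|$.

We first choose the profile $W$. Dilate the extremal $U$ of Lemma \ref{line} so that $\|U'\|_2=c_\sigma\|w_0U\|_2$, where $w_0=|s|^\sigma$. Then $\|U'+w_0U\|_2=\rho_\sigma\|w_0U\|_2$. By approximation, there are $\ell>0$ and $W\in C_c^\infty((-\ell,\ell))$ with $\|W'+w_0W\|_2<\rho\|w_0W\|_2$. Multiplying $W$ by a constant, we arrange that the function $\zeta$ in \eqref{wave} satisfies $|\zeta|\le1$. Since $|e_1\otimes e_1|_\theta=1$,
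\[
\gamma:=\frac1{4\ell}\int_{-\ell}^\ell q(\zeta)\,ds=\frac1{4\ell}\Big(\rho^2\|w_0W\|_2^2-\|W'+w_0W\|_2^2\Big)>0.
\]

Let $J\subset(0,T)$ be an open interval, and let $\Omega$ be one of the sets
\[
\Omega_1:=J\times\{|x|<1\}\times\R^n,\qquad\Omega_2:=J\times\{|x|<1\}\times\{|v|<1\}.
\]
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega,\omega)$, where $d\omega:=\langle v\rangle^{n+\sigma}dz$. This space embeds in $L^p(\Omega)$ for $1\le p\le2$. If $u\in C_c^\infty(\Omega)$, then $\cD u$ is continuous, vanishes outside $\Omega_1$, and is bounded by $C\langle v\rangle^{-n-\sigma}$. In particular, $\|\cD u\|<\infty$. We set
\[
I^\pm(u):=\int_\Omega q(\cD u)^\pm\,d\omega.
\]

\begin{lem}\label{step}
Fix one of the two signs, and let $u\in C_c^\infty(\Omega)$. There is $\chi\in C_c^\infty(\Omega)$ with $\|\chi\|\ge\frac12\|d_\mp(\cD u)\|$ such that $u_\e:=u+\chi\Phi_\e$ satisfies
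\begin{gather}
\lim_{\e\to0}I^\pm(u_\e)=I^\pm(u)\pm\gamma\|\chi\|^2,\label{gain}\\
e_\rho(\cD u_\e)\le e_\rho(\cD u)+C\e^{\sigma/2}\langle v\rangle^{-n-\sigma}\quad\mbox{in }Q_T.\label{err}
\end{gather}
Moreover, $\|u_\e-u\|\to0$, $\cD(u_\e-u)\rightharpoonup0$ in $L^2(\Omega,\omega)$, and $\limsup\|\cD(u_\e-u)\|\le\|\chi\|$.
\end{lem}

\begin{proof}
The function $d_\mp(\cD u)$ is continuous and belongs to $L^2(\Omega,\omega)$. So we can choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le d_\mp(\cD u)$ and $\|\chi\|\ge\frac12\|d_\mp(\cD u)\|$. At a point where $\chi>0$, the closed ball of radius $\chi$ about $\cD u$ lies in $\{\pm q\ge0\}$. As $|Z_\e|\le1$, we have everywhere
\[
q(\cD u+\chi Z_\e)^\pm=q(\cD u)^\pm\pm\big(2\chi\,q(\cD u,Z_\e)+\chi^2q(Z_\e)\big),
\]
where $q(\cdot,\cdot)$ is the bilinear form of $q$. By Proposition \ref{waves}(i), $\|\cD u_\e-\cD u-\chi Z_\e\|\to0$. We also have
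\begin{equation}\label{lip}
|q(P)^\pm-q(P')^\pm|\le C(|P|+|P'|)|P-P'|.
\end{equation}
Hence \eqref{gain} and the last sentence of the lemma follow from Proposition \ref{waves}(ii) and $|\Phi_\e|\le C\e^\sigma$.

Estimate \eqref{err} is asserted, and used, only for the upper sign. In that case $e_\rho(\cD u+\chi Z_\e)=e_\rho(\cD u)$, because both sides vanish where $\chi>0$. So \eqref{err} follows from Proposition \ref{waves}(i).
\end{proof}

The lower sign leads to an exact solution, and the upper sign to large derivatives.

\begin{lem}\label{null}
There is $u\ne0$, vanishing for $t\notin J$ and belonging to $S_0^p$ for all $1<p\le2$, such that $e_\rho(\cD u)=0$ a.e.
\end{lem}

\begin{proof}
Take $\Omega=\Omega_1$ and $u_0\in C_c^\infty(\Omega)$ with $\|u_0\|=3$. Apply Lemma \ref{step} repeatedly with the lower sign, to define $u_{k+1}:=u_k+\chi_k\Phi_{\e_k}$ and $h_k:=\cD(u_{k+1}-u_k)$. We choose $\e_k$ so small that
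\begin{gather*}
I^-(u_{k+1})\le I^-(u_k)-\gamma\|\chi_k\|^2+2^{-k},\qquad\|u_{k+1}-u_k\|\le2^{-k},\\
\|h_k\|^2\le\|\chi_k\|^2+2^{-k},\qquad\sum_{j<k}|(h_j,h_k)|\le2^{-k}.
\end{gather*}
Since $I^-\ge0$, the first inequality gives $\sum\|\chi_k\|^2<\infty$. The last two give
\[
\Big\|\sum_{k=i}^jh_k\Big\|^2\le\sum_{k\ge i}\big(\|\chi_k\|^2+3\cdot2^{-k}\big).
\]
Thus $u_k$ and $\cD u_k$ converge in $L^2(\Omega,\omega)$. So $u_k\to u$ in $S_0^p$ for $1<p\le2$, and $\|u\|\ge1$. Finally, $\|d_+(\cD u_k)\|\le2\|\chi_k\|\to0$, whence $q(\cD u)\ge0$ a.e.
\end{proof}

\begin{lem}\label{large}
For each $\delta>0$ there is $u\in C_c^\infty(\Omega_2)$, $u\neq0$, such that $\|e_\rho(\cD u)\|_p\le\delta\|\cD u\|_p$ for all $p\ge2$.
\end{lem}

\begin{proof}
Take $\Omega=\Omega_2$. For $0\neq\chi\in C_c^\infty(\Omega)$, Proposition \ref{waves} shows that $\int_\Omega q(\cD(\chi\Phi_\e))\,d\omega\to\gamma\|\chi\|^2>0$. So there is $u_0\in C_c^\infty(\Omega)$ with $I^+(u_0)=3$. Apply Lemma \ref{step} repeatedly with the upper sign, to obtain $u_{k+1}=u_k+\chi_k\Phi_{\e_k}$ with
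\[
I^+(u_{k+1})\ge I^+(u_k)+\gamma\|\chi_k\|^2-2^{-k},\qquad e_\rho(\cD u_{k+1})\le e_\rho(\cD u_k)+2^{-k}\langle v\rangle^{-n-\sigma}.
\]
Since $\cD u_k=0$ outside $\Omega_1$, the norms $\|e_\rho(\cD u_k)\|_p$ are bounded uniformly in $k$ and $p\geq2$. Moreover,
\begin{equation}\label{low}
I^+(u_k)\ge1+\gamma\sum_{j<k}\|\chi_j\|^2.
\end{equation}

Suppose that $\|\cD u_k\|$ is bounded. Then so is $I^+(u_k)$, and \eqref{low} gives $\|d_-(\cD u_k)\|\le2\|\chi_k\|\to0$. But \eqref{lip} implies $q(P)^+\le C|P|\,d_-(P)$. Hence $I^+(u_k)\to0$, which contradicts \eqref{low}.

Thus $\|\cD u_k\|$ is unbounded. As $\Omega_2$ is bounded, $\|\cD u_k\|\le C\|\cD u_k\|_p$ with $C$ independent of $k$ and $p\ge2$. A suitable $u_k$ therefore has the required property.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm5}.}
For $P=(r,M)$ with $|M|_\theta>0$, let $\kappa$ be the point of $[-\rho,\rho]$ nearest to $(r-\Tr M)/|M|_\theta$, and set
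\[
\mathbf B(P):=Id+\frac{\kappa}{|M|_\theta}\big\{(1-\theta)(\Tr M)Id+\theta M\big\}.
\]
If $|M|_\theta=0$, set $\mathbf B(P):=Id$. The map $\mathbf B$ is Borel, and it takes values in $\cC_{\theta,\rho}$ by the Cauchy--Schwarz inequality for $|\cdot|_\theta$. By construction,
\begin{equation}\label{select}
|r-\Tr(\mathbf B(P)M)|=e_\rho(P).
\end{equation}
Part (i) follows by taking $u$ from Lemma \ref{null} and $B:=\mathbf B(\cD u)$.

For (ii), choose pairwise disjoint open intervals $J_j,J_j'\subset(0,T)$, $j\ge1$. Their lengths tend to $0$. We apply the two lemmas with $\rho+1/j>\rho_\sigma$ in place of $\rho$. Let $u_j$ be given by Lemma \ref{null} on $J_j$, and $u_j'$ by Lemma \ref{large} on $J_j'$ with $\delta=1/j$. Define
\[
B:=\mathbf B(\cD u_j)\ \mbox{ for }t\in J_j,\qquad B:=\mathbf B(\cD u_j')\ \mbox{ for }t\in J_j',\qquad B:=Id\ \mbox{ elsewhere}.
\]
Let $u=u_j$ if $p\le2$, and $u=u_j'$ if $p>2$. Since $e_\rho(P)\le e_{\rho+1/j}(P)+\sqrt n\,|P|/j$, \eqref{select} gives
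\[
\|Yu-\Tr(B\cH u)\|_p=\|e_\rho(\cD u)\|_p\le\frac{1+\sqrt n}{j}\|\cD u\|_p.
\]
Integrating $\partial_tu^\sharp=(Yu)^\sharp$, we also get $\|u\|_p\le(|J_j|+|J_j'|)\|Yu\|_p$. Letting $j\to\infty$ proves (ii). \qed

\section{Appendix. Proof of Proposition \ref{waves}}

Away from the jumps of $s_\e$, we have $\partial_ts_\e=\e^{-\sigma}$, and so $Y\varphi_\e=0$. Hence $Y\Phi_\e=W'(s)\cos\varphi_\e$. As a function of $v$, $\Phi_\e$ is a plane wave with frequencies $\pm se_1/\e$. Thus \eqref{symbol} gives $\cH\Phi_\e=-|s|^\sigma W(s)\cos\varphi_\e\,e_1\otimes e_1$. Altogether, $\cD\Phi_\e=Z_\e$. We also note that
\[
|\Phi_\e|\le C\e^\sigma,\qquad|\nabla_v\Phi_\e|\le C\e^{\sigma-1}.
\]

We prove (i). The term $Y(\chi\Phi_\e)-\chi Y\Phi_\e=\Phi_\e Y\chi$ is $O(\e^\sigma)$ and has compact support. If $\sigma=2$, the Leibniz rule shows that $\cH(\chi\Phi_\e)-\chi\cH\Phi_\e$ is $O(\e)$ with compact support. If $\sigma<2$, it suffices to estimate
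\begin{multline*}
D^\sigma(\chi\Phi_\e)-\chi D^\sigma\Phi_\e=\Phi_\e D^\sigma\chi\\
+C_{n,\sigma}\int_{\R^n}\big(\chi(v+y)-\chi(v)\big)\big(\Phi_\e(v+y)-\Phi_\e(v)\big)\frac{y\otimes y}{|y|^{n+2+\sigma}}\,dy.
\end{multline*}
We have $|\Phi_\e(v+y)-\Phi_\e(v)|\le C\e^\sigma\min\{1,|y|/\e\}\le C\e^{\sigma/2}|y|^{\sigma/2}$, and $\min\{1,|y|\}|y|^{-n-\sigma/2}$ is integrable. So the expression is $O(\e^{\sigma/2})$ uniformly. Suppose that $\chi=0$ for $|v|\ge R$. For $|v|\ge2R$, the expression equals $D^\sigma(\chi\Phi_\e)(v)$, which is bounded by $C\e^\sigma|v|^{-n-\sigma}$. This proves (i).

For (ii), all the functions involved are uniformly bounded, so it suffices to test with functions in $C_c^\infty(\R^{1+2n})$. Integration by parts in $x_1$ shows that $\zeta(s_\e)\cos\varphi_\e$ and $q(\zeta(s_\e))\cos2\varphi_\e$ tend weakly to $0$. Now
\[
q(Z_\e)=\tfrac12q(\zeta(s_\e))+\tfrac12q(\zeta(s_\e))\cos2\varphi_\e,
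\]
and the first term is a periodic function of $t/\e^\sigma$, which converges weakly to its mean. \qed

\end{document}
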